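\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{ithm}{Theorem}
\newtheorem{icor}[ithm]{Corollary}
\newtheorem*{mthm}{Meta-Theorem}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}
\title{A finitely presented simple group with a fixed point in every reasonable space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

By a classical theorem of P.~A.~Smith, a finite $p$-group acting on a finite-dimensional mod-$p$ acyclic space has a fixed point. Arzhantseva et al.~\cite{ABJ} found infinite finitely generated groups that do this for all $p$ at once (see also~\cite{MO}). For cellular actions, torsion-free examples are due to Fournier-Facio--Sun~\cite{FFS} and Petrosyan~\cite{Pet}. All these groups come from infinite small cancellation constructions, and the authors of~\cite{ABJ} point out that they know no finitely presented example.

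The results available for finitely presented groups concern more special spaces. Chatterji and Kassabov~\cite{CK1} gave an explicit finite presentation of a group that contains $\SL_\infty(\Z)$ and is normally generated by it. Such a group acts trivially on compact manifolds, on contractible manifolds and on uniformly locally finite CAT(0) complexes. They recently obtained a non-explicit example with property~(T)~\cite{CK2}. Kato~\cite{Kato} proved that semisimple actions of Thompson's group $V$ on finite-dimensional complete CAT(0) spaces have fixed points. One would like to have the following.

\begin{mthm}
Some infinite finitely presented group has a fixed point whenever it acts on a ``reasonable'' space.
\end{mthm}

Normal generation by $\SL_\infty(\Z)$ does not give this, since $\SL_\infty(\Z)$ has a fixed-point-free action on a tree. We prove the Meta-Theorem with the following meaning of the word. A space $X$ is \emph{reasonable at the prime $p$} if it is paracompact Hausdorff, has finite covering dimension, and its total \v Cech cohomology $H^*(X;\F_p)$ is finite-dimensional. Neither finiteness condition can be dropped, because every group acts freely on a graph and on a contractible complex.

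\begin{ithm}\label{main}
There is an explicit finite presentation of a \emph{simple} group $\Gamma$ that contains $\SL_\infty(\Z)$, has property~\textup{(T)}, and satisfies:
\begin{itemize}
\item[$(*)$] for every prime $p$ and every action by homeomorphisms on a space $X$ reasonable at $p$, the restriction $H^*(X;\F_p)\to H^*(X^\Gamma;\F_p)$ is an isomorphism.
\end{itemize}
\end{ithm}

\begin{icor}\label{cor}
Every action of $\Gamma$ on a non-empty reasonable space, for instance on a CAT(0) space of finite covering dimension, has a fixed point. Every action on a closed manifold is trivial, and so is every simplicial action on a reasonable connected locally finite complex.
\end{icor}

The proof also applies to some familiar groups of type $F_\infty$.

\begin{ithm}\label{V}
Thompson's group $V$ and the Brin--Thompson groups $nV$ satisfy~$(*)$.
\end{ithm}

These proofs use torsion heavily, but for cellular actions it can be avoided.

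\begin{ithm}\label{tf}
There is an infinite finitely presented \emph{torsion-free} group $\Xi$ with the following property. If $k$ is a field and $X$ is a finite-dimensional $\Xi$-CW-complex with $\dim H_*(X;k)<\infty$, then $H_*(X^\Xi;k)\to H_*(X;k)$ is an isomorphism. In particular $X^\Xi$ is non-empty if $X$ is.
\end{ithm}

The group $\Xi$ is neither simple nor explicit, and we prove nothing about its non-cellular actions. Two recent preprints are used. Property~(T) for $\Gamma$ rests on property~(T) for $nV$ with $n$ large, due to Sauer and Schesler~\cite{SS}, and Theorem~\ref{tf} uses a small cancellation theorem from~\cite{FFS}. The announced proof of the Boone--Higman conjecture~\cite{OAI} places $\SL_\infty(\Z)$ in some finitely presented simple group; we do not use it.

Sections~\ref{bricks} and~\ref{endos} set up a group of affine maps and a way of cutting it into pieces. Section~\ref{gamma} defines $\Gamma$ and establishes its algebraic properties. The topology is in Section~\ref{alt}, which treats large alternating groups, and Section~\ref{thompson} passes from those to Thompson-like groups. Section~\ref{notorsion} builds $\Xi$, and the main results are deduced in Section~\ref{proofs}.

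\section{An affine group and its bricks}\label{bricks}

Our construction combines the affine actions on $2$-adic integers used by Scott~\cite{Sco} with the twisted Brin--Thompson groups of Belk and Zaremsky~\cite{BZ}. As in~\cite{CK1}, Thompson's group $F$ keeps the number of relations finite, through the following standard fact.

\begin{lemma}\label{orbit}
Let a finitely presented group $G$ act on a group $N$, permuting the generators and the relators of a presentation of $N$ with finitely many orbits. If the stabilizers of the generators are finitely generated, then $N\rtimes G$ is finitely presented.
\end{lemma}
\begin{proof}
Add to a presentation of $G$ one generator from each orbit, relations saying that it commutes with the generators of its stabilizer, and one relator from each orbit.
\end{proof}

Let $S$ be the set of dyadic rationals in $[0,1)$. The group $F$ is finitely presented and acts on $S$, fixing $0$. It has finitely many orbits on each $S^k$, stabilizers of finite sets are finitely generated, and every non-trivial element moves infinitely many points~\cite{CFP}. We index the rows and columns of $\SL_\infty(\Z)$ by $S$.

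Let $C$ be the ring of $2$-adic integers, identified with $\{0,1\}^{\mathbb N}$ by binary digits, and put $Y=C^S$. The group
$$L=\bigl(\Z^{\oplus S}\rtimes\SL_\infty(\Z)\bigr)\rtimes F$$
acts faithfully on $Y$ by affine maps, with $F$ permuting the coordinates.

For $i=0,1$ let $\sigma^s_i:Y\to Y$ replace $x_s$ by $2x_s+i$, that is, prefix the digit $i$ to $x_s$. Put $\sigma_i=\sigma_i^0$. For $s\neq0$ let $\rho_s\in L$ be the rotation $(x_0,x_s)\mapsto(-x_s,x_0)$, so that $\sigma_i^s=\rho_s\sigma_i\rho_s^{-1}$. Write $\rho=\rho_{1/2}$. A \emph{brick} is a composite of $\sigma_0,\sigma_1$ and elements of $L$. Let $L_0<L$ be the stabilizer of the unordered partition $\{\sigma_0Y,\sigma_1Y\}$. The $L$-translates of this partition are the partitions into level sets of the non-zero linear forms $Y\to\F_2$ that involve finitely many coordinates.

\begin{lemma}\label{L}
(a) The group $L$ is finitely presented.

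(b) The group $L_0$ is finitely generated, and $L=L_0\cup L_0\rho L_0$.

(c) If two bricks $u,u'$ have the same image, then $u^{-1}u'\in L$.
\end{lemma}
\begin{proof}
(a) The group $\Z^{\oplus S}\rtimes\SL_\infty(\Z)$ is generated by the elementary matrices $e_{st}$ and the unit translations $a_s$. It is presented by the Steinberg relations, the relations $(e_{st}e_{ts}^{-1}e_{st})^4=1$ \cite[\S10]{Mil}, the relations $[a_s,a_t]=1$, and the formulas for $e_{st}a_re_{st}^{-1}$. Each relation involves at most four elements of $S$, so Lemma~\ref{orbit} applies.

(b) The group $L_0$ contains $F$ and the translations. A matrix belongs to it exactly when row $0$ is even off the diagonal. We claim that such matrices are generated by the $e_{st}$ with $s\ne0$ and the $e_{0t}^2$, which form finitely many $F$-orbits.

Right multiplication by these generators runs Euclid's algorithm on row $0$. First gather the even entries into one entry $b$, and let $a$ be the odd diagonal entry. Then alternately reduce $b$ modulo $2a$ to get $|b|<|a|$, and $a$ modulo $b$ to get $|a|<|b|$, until $b=0$ and $a=\pm1$. Since $(e_{t0}e_{0t}^{-2})^2$ changes the signs of $x_0$ and $x_t$, we may assume $a=1$. What remains is a product of $e_{st}$ with $s\neq 0$.

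The double coset decomposition holds because $\SL_n(\Z)$ is $2$-transitive on the non-zero linear forms modulo $2$.

(c) The map $u^{-1}u'$ has the form $x\mapsto Agx+b$. Here $g\in F$, the finitary matrix $A$ and the finitely supported vector $b$ have entries in $\Z[1/2]$, and $\det A\in 2^{\Z}$. As this map is a bijection of $Y$, the entries of $b$, $A$ and $A^{-1}$ lie in $C\cap\Z[1/2]=\Z$. Hence $\det A=1$.
\end{proof}

\section{The endomorphisms $\iota_u$}\label{endos}

If $g$ is a permutation of a set and $u$ is an injection of that set into itself, let $\iota_u(g)$ be equal to $ugu^{-1}$ on the image of $u$ and to the identity elsewhere. We identify a binary word with the map $C\to C$ that prefixes it, and call its image a \emph{cone}. These maps act on the coordinate $x_0$ of $Y$, so $\iota_0=\iota_{\sigma_0}$ and $\iota_1=\iota_{\sigma_1}$.

Let $\cU$ be the monoid of injections $C\to C$ obtained by cutting $C$ into finitely many cones and changing the prefix of each. Its group of units is $V$, which is simple and finitely presented~\cite{CFP}. Under post-composition, the non-surjective elements of $\cU$ form one $V$-orbit, with stabilizers isomorphic to $V$. The pairs with disjoint images form two orbits.

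Let $\Delta$ be the group generated by $V$ and by copies $L_u=\{\ell_u:\ell\in L\}$ of $L$, for $u\in\cU$, subject to
$$v\ell_uv^{-1}=\ell_{vu}\quad(v\in V),\qquad [L_u,L_{u'}]=1\quad\text{if $u,u'$ have disjoint images.}$$
It is finitely presented by Lemma~\ref{orbit}, and it acts on $Y$ with $\ell_u$ acting as $\iota_u(\ell)$.

The rules $v\mapsto\iota_u(v)$ and $\ell_w\mapsto\ell_{uw}$ define an endomorphism $\iota_u$ of $\Delta$, compatible with this action. Checking on generators gives
\begin{equation}\label{iota}
\iota_u\iota_w=\iota_{uw},\qquad \iota_{vu}(g)=v\iota_u(g)v^{-1},\qquad[\iota_u(\Delta),\iota_{u'}(\Delta)]=1
\end{equation}
for $v\in V$ and for $u,u'$ with disjoint images.

\begin{lemma}\label{quot}
For a finite set $R\subset\Delta$, the group $\Delta_R=\Delta/\langle\!\langle R\cup\iota_0(R)\rangle\!\rangle$ is finitely presented, and every $\iota_u$ descends to it.
\end{lemma}
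\begin{proof}
By \eqref{iota}, each $\iota_u(r)$ and each $\iota_u\iota_0(r)$ is conjugate to $r$ or to $\iota_0(r)$.
\end{proof}

It is convenient to view $\Delta_R$ as a groupoid with objects $1,2,3,\dots$, where the set of morphisms $n\to m$ is a copy of $\Delta_R$. The words $0,10,\dots,1^{n-2}0,1^{n-1}$, denoted $c_{n,1},\dots,c_{n,n}$, identify $Y\times\{1,\dots,n\}$ with $Y$. If $R$ acts trivially on $Y$, a morphism $n\to m$ therefore acts as a bijection from $n$ copies of $Y$ to $m$ copies.

For $f:n\to m$ and $f':n'\to m'$ put
$$f\oplus f'=v_{m,m'}\,\iota_0(f)\,\iota_1(f')\,v_{n,n'}^{-1},$$
where $v_{n,n'}\in V$ sends $0c_{n,i}$ to $c_{n+n',i}$ and $1c_{n',j}$ to $c_{n+n',n+j}$. The permutations of the $c_{n,i}$ are automorphisms of $n$. By \eqref{iota}, the operation $\oplus$ is associative and respects composition, and block permutations permute the summands. It acts as the disjoint union of bijections.

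We regard $\ell\in L$ as the morphism $\ell_{\id}:1\to1$, and write $\sigma:2\to1$ for the morphism given by $1\in\Delta_R$. It acts by $\sigma_0$ and $\sigma_1$ on the two copies of $Y$.

\begin{defi}
A \emph{forest} is a composite of permutations and of morphisms $\id\oplus x\oplus\id$ with $x\in L\cup\{\sigma\}$, where the identity summands may be absent. A \emph{tree with $n$ leaves} is a forest $n\to1$. It acts by $n$ bricks, whose images partition $Y$ and are called its \emph{pieces}.
\end{defi}

Forests generate the groupoid, since elements of $V$ are given by pairs of trees and $\ell_u$ is $V$-conjugate to $\ell$ or to $\ell\oplus\id$. Every forest is a sum of trees composed with a permutation. A tree with one leaf lies in $L$, and any other tree has the form $\ell\sigma(f_0\oplus f_1)\tau$ with $f_0,f_1$ trees and $\tau$ a permutation.

\section{The group $\Gamma$}\label{gamma}

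\begin{defi}
Let $\Gamma$ be the image of $\Delta$ in the homeomorphism group of $Y$.
\end{defi}

For trees with $n$ leaves, write $f\approx f'$ if $f'=f(\ell_1\oplus\dots\oplus\ell_n)\tau$ for some $\ell_i\in L$ and some permutation $\tau$. If $f$ and $f'$ have the same pieces, Lemma~\ref{L}(c) provides unique $\ell_i$ and $\tau$ that make this equation true for the actions on $Y$.

The pieces of $\beta=\sigma(\rho\sigma\oplus\rho\sigma)$ are the four classes of $(x_0,x_{1/2})$ modulo $2$, so $\rho\beta$ has the same pieces as $\beta$. Let $R$ consist of the resulting finitely many relations
\begin{equation}\label{rels}
\ell\sigma\approx\sigma\quad\text{for the generators $\ell$ of $L_0$},\qquad\rho\beta\approx\beta .
\end{equation}
In $\Delta_R$ the first relation then holds for all $\ell\in L_0$. The next result is the promised presentation; compare~\cite{Zar} for twisted Brin--Thompson groups.

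\begin{prop}\label{fp}
The map $\Delta_R\to\Gamma$ is an isomorphism.
\end{prop}
\begin{proof}
\emph{Step 1. If every piece of a tree $f$ lies in a piece of $\ell\sigma$, then $f=\ell\sigma f'$ for some forest $f'$.}

We use induction on the number of leaves, which is at least $2$. After multiplying on the left by an element of $L$, we may assume $f=\sigma(f_0\oplus f_1)\tau$. If $\ell\in L_0$, we are done by \eqref{rels}.

Otherwise $\ell\in L_0\rho L_0$. Left multiplication by $L_0$ preserves the form of $f$, so by \eqref{rels} we may assume $\ell=\rho$. Then $x_{1/2}$ has constant parity on each piece of $f$, and hence on each piece of $f_0$ and $f_1$. By induction $f_i=\rho\sigma f_i'$. Thus $f=\beta(f_0'\oplus f_1')\tau$, and the relation $\rho\beta\approx\beta$ rewrites this as $\rho\sigma$ times a forest.

\emph{Step 2. Trees with the same action are equal.}

For one leaf this is the faithfulness of $L$. Otherwise one tree is $\ell\sigma f$, and by Step~1 the other is $\ell\sigma f'$, where the forests $f,f'$ have the same action. They are sums of two smaller trees composed with the same permutation, so induction applies.

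\emph{Step 3. Every morphism has the form $f f'^{-1}$ with $f,f'$ forests.}

It suffices to show that $(\id\oplus\sigma\oplus\id)^{-1}f$ has this form when $f$ is a forest. This reduces to $\sigma^{-1}f$ with $f$ a tree. For each brick $u$ of $f$, the parity of the $0$-th coordinate of $ux$ is an affine form in $x$. Either it is constant, or its level sets are the pieces of some $\ell\sigma$. Let $f_2$ be the sum over the leaves of $\id$ or $\ell\sigma$ accordingly. Step~1 gives $ff_2=\sigma f_1$, so $\sigma^{-1}f=f_1f_2^{-1}$.

Finally, if $ff'^{-1}:1\to1$ acts trivially, then $f=f'$ by Step~2.
\end{proof}

The maps $\sigma_0^s,\sigma_1^s$ are the bricks of a tree. So every subdivision of $Y$ obtained by repeatedly halving along coordinates comes from a tree. In particular $\Gamma$ contains the group $nV$ acting on any $n$ of the coordinates.

\begin{prop}\label{simple}
The group $\Gamma$ is generated by $V$ and $\iota_0(L)$, and it is simple.
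\end{prop}
\begin{proof}
By definition $\Gamma$ is generated by $V$, $\iota_0(L)$ and $L$. The relations \eqref{rels} express $L_0$ and $\rho$ in terms of $V$ and $\iota_0(L)$, because $\beta\in\iota_0(\rho)\iota_1(\rho)V$. This proves the first claim.

The groups $V$ and $\Z^{\oplus S}\rtimes\SL_\infty(\Z)$ are perfect. For $g\in F$ we have $\iota_0(g)=\iota_{00}(g)\iota_{01}(g)$, and these three elements are conjugate. Hence $\Gamma$ is perfect.

Let $N$ be a normal subgroup containing some $g\ne1$. A fine enough tree has a piece $U$ with $gU\cap U=\emptyset$. Viewed as an element of $\Gamma$, that tree conjugates some $\iota_{c_{n,i}}(\Gamma)$ to a subgroup supported on $U$. For $a,b\in\Gamma$ supported on $U$ we have $[a,b]=[[a,g],b]\in N$. As $\Gamma$ is perfect, $N$ contains $\iota_{c_{n,i}}(\Gamma)$ and so its conjugate $\iota_0(\Gamma)$. Then $N$ meets the simple group $V$ non-trivially, and $N=\Gamma$.
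\end{proof}

By \cite[Theorem~1.1]{SS}, the group $nV$ has property~(T) for all large $n$. The idea of producing commuting projections from weak limits, used below, also appears in that paper.

\begin{prop}\label{T}
The group $\Gamma$ has property~\textup{(T)}.
\end{prop}
\begin{proof}
Choose a finite set $T\subset S$ containing $0$, with $n=|T|\geq3$ so large that the copy $K$ of $nV$ acting on $C^T$ has property~(T). Generate $L$ by a finite set $D$ of elementary matrices, unit translations and elements of $F$. Each $\ell\in D$ commutes with $\sigma^r_0$ and $\sigma^r_1$ for some $r\in T$, so that
\begin{equation}\label{split}
\ell=\iota_{\sigma_0^r}(\ell)\,\iota_{\sigma_1^r}(\ell).
\end{equation}

Let $\mathcal E$ be the set of non-surjective injections of $C^T$ that are piecewise given by prefix changes; they act on $Y$. Write $u\perp u'$ if $u,u'\in\mathcal E$ have disjoint images that do not cover. The group $K$ is transitive on $\mathcal E$ and on the pairs $u\perp u'$.

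Take a unitary representation of $\Gamma$, and let $P$ be the projection onto the $K$-invariant vectors. The operator $Q_\ell=P\iota_u(\ell)P$ does not depend on $u\in\mathcal E$. We claim that
\begin{equation}\label{mult}
Q_\ell Q_{\ell'}=P\iota_u(\ell)\iota_{u'}(\ell')P\qquad\text{whenever }u\perp u'.
\end{equation}

Let $\xi$ be $K$-invariant and put $\xi_w=\iota_w(\ell')\xi$ for $w\in\mathcal E$. Then $\gamma\xi_w=\xi_{\gamma w}$ for $\gamma\in K$, so $\langle\xi_w,\xi_{w'}\rangle$ is a constant $a$ for $w\perp w'$. Choose $z\in C^T$ outside the image of $u$, and $u_j\perp u$ whose images avoid $z$ and converge to it. We may assume that $\xi_{u_j}$ converges weakly to some $\eta$.

We have $\langle\eta,\xi_w\rangle=a$ whenever the image of $w$ avoids $z$. Hence $\|\eta\|^2=a$, and $\langle\eta,\gamma\eta\rangle=a$ for every $\gamma\in K$ that moves $z$. Such $\gamma$ therefore fix $\eta$, and they generate $K$. So $\eta=P\eta=P\xi_{u'}$. Finally, $P\iota_u(\ell)\xi_{u_j}=P\iota_u(\ell)\xi_{u'}$ for all $j$, since some $\gamma\in K$ has $\gamma u=u$ and $\gamma u_j=u'$. Passing to the limit proves \eqref{mult}.

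By \eqref{mult} the $Q_\ell$ commute, and by \eqref{split} and \eqref{mult} we have $Q_\ell^2=Q_\ell$ for $\ell\in D$. An idempotent contraction is an orthogonal projection. A vector fixed by $Q_\ell$ is fixed by $P$, and comparing norms shows that it is fixed by $\iota_0(\ell)$. By Proposition~\ref{simple}, the range of $Q=\prod_{\ell\in D}Q_\ell$ consists of $\Gamma$-invariant vectors.

If $\xi_i$ are almost invariant unit vectors, then $\|P\xi_i-\xi_i\|\to0$ by property~(T) for $K$. Hence $\|Q\xi_i-\xi_i\|\to0$, and $Q\neq0$.
\end{proof}

\section{Actions of $\Alt(N)$}\label{alt}

Fix a prime $p$ and an integer $c\geq1$. Cohomology is \v Cech cohomology with coefficients in $\F_p$. Let $\cX$ be the class of paracompact Hausdorff spaces $X$ with $\dim X\le c$ and $\dim H^*(X)\le c$. A group $G$ acting on $X$ is \emph{invisible} if $H^*(X,X^G)=0$. Let $\cS(p,c)$ be the class of groups that are invisible for all their actions on spaces in $\cX$. This section proves:

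\begin{thm}\label{altthm}
For all sufficiently large $N$, the group $\Alt(N)$ belongs to $\cS(p,c)$.
\end{thm}

Combining Smith theory with a homological Helly theorem is the method of~\cite{ABJ}. We need a version of the latter that works one degree at a time.

\begin{lemma}\label{helly}
Let $Z_1,\dots,Z_m$ be closed subsets of $X\in\cX$ with $m\ge c+2$, and put $Z_I=\bigcap_{i\in I}Z_i$. Let $t\geq 0$. Suppose that $H^j(X,Z_I)=0$ for all $j>t$ when $0<|I|<m$, and that $H^t(X,Z_I)=0$ when $|I|=m-1$. Then $H^t(X,\bigcap_iZ_i)=0$.
\end{lemma}
\begin{proof}
For closed $Z$, the group $H^*(X,Z)$ is the cohomology of the constant sheaf $\F_p$ on $X\smallsetminus Z$ extended by zero. Let $\cF_0$ be this sheaf for $Z=\bigcup Z_i$, and let $\cF_k$ be the sum of these sheaves for $Z=Z_I$ with $|I|=k$.

The alternating sums of inclusions give a sequence $0\to\cF_0\to\dots\to\cF_m\to0$. It is exact: each stalk is the augmented cochain complex of a simplex, or its cochain complex relative to a non-empty face. Let $\cK_k$ be the image of $\cF_k$ in $\cF_{k+1}$. The hypotheses give injections
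$$H^t(\cF_m)=H^t(\cK_{m-1})\hookrightarrow H^{t+1}(\cK_{m-2})\hookrightarrow\dots\hookrightarrow H^{t+m-1}(\cK_0).$$
The last group vanishes because $t+m-1>\dim X$.
\end{proof}

\begin{lemma}\label{closure}
The class $\cS(p,c)$ is closed under extensions. It contains every group generated by $m\ge c+2$ subgroups of which any $k$, for $0<k<m$, generate a group in $\cS(p,c)$.
\end{lemma}
\begin{proof}
If $N\lhd G$ is invisible, then $X^N\in\cX$ and $X^G=(X^N)^{G/N}$. For the second claim apply Lemma~\ref{helly} for every $t$.
\end{proof}

Unless $X$ is acyclic, finite $p$-groups need not be invisible. The main point is that inside a large alternating group they are forced to be. To measure the defect, put
$$\Phi(X)=\sum_j(j+1)\dim H^j(X)\le c(c+1).$$
Recall the Smith inequalities \cite[Theorem~III.7.9]{Bre}. If $g$ of order $p$ acts on $X$ and preserves a closed subset $Z$, then for each $n$ and each of the two special Smith cohomologies $H^*_{\rm sp}$,
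$$\dim H^n_{\rm sp}(X,Z)+\sum_{j\ge n}\dim H^j(X^g,Z^g)\le\sum_{j\ge n}\dim H^j(X,Z).$$

\begin{lemma}\label{smith}
Let a finite $p$-group $P$ act on $X\in\cX$, and let $Q\le P$.

(a) We have $X^P\in\cX$ and $\Phi(X^P)\le\Phi(X^Q)$, with equality exactly when $H^*(X^Q,X^P)=0$. In particular, if $P$ is invisible then so is $Q$.

(b) If $P$ is generated by invisible subgroups of order $p$, then $P$ is invisible.
\end{lemma}
\begin{proof}
(a) Using a subnormal series we may assume $Q=1$ and $|P|=p$. Take $Z=\emptyset$ and sum the inequalities over $n$. This gives $\Phi(X^P)\le\Phi(X)$. If equality holds, all special groups vanish, and the Smith exact sequence shows that restriction is an isomorphism. The converse is clear.

(b) Let $D$ be the conjugation-invariant set of elements that generate invisible subgroups of order $p$. Let $Q$ be maximal among the invisible subgroups generated by subsets of $D$, and suppose $Q\neq P$. Take a series $Q=Q_0\lhd\dots\lhd Q_k=P$, and the least $i$ for which there is some $g\in D\cap Q_i$ outside $Q$.

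The element $g$ normalizes $D\cap Q_{i-1}=D\cap Q$, and hence $Q$. The Smith inequality for $Z=X^Q$ gives $H^*(X^g,X^{Q\langle g\rangle})=0$. So $Q\langle g\rangle$ is invisible, a contradiction.
\end{proof}

The next lemma is a form of Heller's bound on the rank of free actions~\cite{Hel}.

\begin{lemma}\label{rank}
There is $r_0$ with the following property. If $E=(\Z/p)^{r_0}$ acts on $W\in\cX$, freely outside a closed invariant set $Z$, and if $\dim H^*(W,Z)\le2c$, then $H^*(W,Z)=0$.
\end{lemma}
\begin{proof}
Pass to a subgroup of index at most $|\GL_{2c}(\F_p)|$, so that $E$ acts trivially on $H^*(W,Z)$. Let $r$ be its rank. There is a spectral sequence
$$E_2^{s,t}=H^s(E)\otimes H^t(W,Z)\ \Longrightarrow\ H^{s+t}(W/E,Z/E).$$
The abutment vanishes above degree $c$, since passing to the orbit space does not raise the cohomological dimension \cite[Proposition~A.11]{Qui}.

Put $h_s=\dim H^s(E)=\binom{r+s-1}{s}$, and suppose that $t$ is the lowest non-zero row. Then $E_2^{c+1,t}$ has dimension at least $h_{c+1}$. It must be killed by incoming differentials, whose sources have total dimension at most $2c\,h_{c-1}$. This is impossible for large $r$.
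\end{proof}

\begin{lemma}\label{orderp}
If $N$ is large and $\Alt(N)$ acts on $X\in\cX$, then all its subgroups of order $p$ are invisible.
\end{lemma}
\begin{proof}
Let $r=c(c+1)r_0$, and let $E=(\Z/p)^r$ act regularly on $p^r$ of the $N$ points. Subgroups of $E$ of the same rank are conjugate in $\Alt(N)$: use $\GL_r(\F_p)$, and correct the sign on two spare points. So $\Phi(X^{E'})$ is a non-increasing function $\phi(k)$ of the rank $k$ of $E'\leq E$.

Suppose $\phi(0)>\phi(1)$. Since $\phi$ drops at most $c(c+1)$ times, there is $k$ with $k+r_0\le r$ and
$$\phi(k)>\phi(k+1)=\dots=\phi(k+r_0).$$
Take $E'<E''\le E$ of ranks $k$ and $k+r_0$. Let $\bar E=E''/E'$ act on $W=X^{E'}$, and let $Z$ be the union of the sets $W^B$ for $1\neq B\le\bar E$.

This family of sets is closed under intersections, and $H^*(W^B,W^{\bar E})=0$ by Lemma~\ref{smith}(a). So $H^*(Z,W^{\bar E})=0$ by Mayer--Vietoris. Therefore $H^*(W,Z)\cong H^*(W,W^{\bar E})$, which is non-zero and has dimension at most $2c$. This contradicts Lemma~\ref{rank}.

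Thus $\phi(0)=\phi(1)$, that is, products of exactly $p^{r-1}$ disjoint $p$-cycles are invisible. By Lemma~\ref{smith}, a product of commuting invisible elements of order $p$ is invisible. Let $z,z'$ be disjoint $p$-cycles, and let $w$ be a product of $p^{r-1}-1$ further disjoint ones. For odd $p$, the element $z=(z^2w)(zw)^{-1}$ is invisible. For $p=2$, the element $zz'=(zw)(z'w)$ is invisible. Every element of order $p$ in $\Alt(N)$ is a product of commuting elements of these types.
\end{proof}

The following generators are modelled on those of Caprace and Kassabov~\cite{CaK}.

\begin{lemma}\label{tri}
For $m\ge3$, the group $\Alt(p^{2m})$ is generated by $m$ elementary abelian $p$-subgroups, any $m-1$ of which generate a $p$-group.
\end{lemma}
\begin{proof}
Let $q=p^2$, and index the coordinates of $\F_q^m$ modulo $m$. Let $t_i(\varphi)$ add a function $\varphi$ of the other coordinates to $x_i$. Let $U_i$ consist of the $t_i(\varphi)$ where $\varphi$ depends only on $x_{i+1}$. These permutations are even. If one $U_i$ is omitted, the others generate a triangular group, which lies in an iterated wreath product of copies of $\F_q$ and so is a $p$-group.

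The group $G$ generated by all the $U_i$ contains $\F_q^m\rtimes\SL_m(\F_q)$, so it is $2$-transitive. Let $\delta$ be the indicator function of $0$. If $t_{i+1}(\varphi)\in G$ with $\varphi$ depending on $x_{i+2},\dots,x_m$, then a commutator with $t_i(\delta(x_{i+1}))$ gives
$$t_i\bigl(\delta(x_{i+1}+\varphi)-\delta(x_{i+1})\bigr)\in G.$$
The new function of $x_{i+1},\dots,x_m$ is non-zero at twice as many points as $\varphi$. Starting from $t_{m-1}(\delta(x_m))$, we reach an element $g\in G$ that moves exactly $s=2^{m-2}q$ points, and $s^2\le q^m$.

Fix a point $\alpha$ moved by $g$, and conjugate $g$ by a random element of the stabilizer of $\alpha$. The expected number of other points common to the two supports is $(s-1)^2/(q^m-1)<1$. So for some conjugate the supports meet only in $\alpha$, and the commutator is a $3$-cycle. A $2$-transitive group containing a $3$-cycle contains the alternating group.
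\end{proof}

\begin{proof}[Proof of Theorem~\ref{altthm}]
Lemmas~\ref{orderp}, \ref{tri}, \ref{smith}(b) and~\ref{helly} show that $\Alt(p^{2m})\in\cS(p,c)$ for all large $m$.

We now find, by downward induction on $t$, an integer $N_t$ such that $H^j(X,X^{\Alt(N)})=0$ for all $j\ge t$, all $N\ge N_t$ and all actions on spaces $X\in\cX$. This is trivial for $t=c+1$.

Given $N_{t+1}$, choose $N_t=p^{2m}\ge N_{t+1}+c+5$ with $\Alt(N_t)\in\cS(p,c)$, and use induction on $N\geq N_t$. For $N>N_t$, split the $N$ points into a set $\Omega$ and $c+2$ further points $i$. Let $Z_i$ be the fixed set of $\Alt(\Omega\cup\{i\})$. Then $Z_I$ is the fixed set of $\Alt(\Omega\cup I)$, and Lemma~\ref{helly} gives the vanishing in degree $t$. The case $t=0$ is the theorem.
\end{proof}

\section{Actions of Thompson-like groups}\label{thompson}

Let $Y'$ be a set. Binary words and the group $V$ act on the first factor of $C\times Y'$.

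\begin{thm}\label{tl}
Let $G$ be a finitely generated perfect group of permutations of $C\times Y'$ that contains $V$ and $\iota_0(G)$ and is generated by them. Then $G\in\cS(p,c)$ for all $p$ and $c$.
\end{thm}
\begin{proof}
If $\Omega$ is a finite set of injections of $C\times Y'$ with disjoint images, then $\Alt(\Omega)$ acts on $C\times Y'$ by $\tau(ux)=\tau(u)x$, fixing all other points.

Let $g_1,\dots,g_k$ generate $G$, and put $m=c+2$. Take a bouquet of $k+1$ cycles of length $m$, numbered $0,\dots,k$, with common vertex $o$. Colour the edges of each cycle $1,\dots,m$ in order, starting from $o$. Let $r_j\ne o$ be the other end of the edge of colour $m$ in cycle $j$. Partition $C$ into cones, one for each vertex, and identify each vertex $r$ with the corresponding word.

Choose $n\geq 2$ such that $\Alt(N)\in\cS(p,c)$ for all $N\ge2^n$, and put
$$[r]=\{rw:|w|=n\},\qquad[r]^+=\{rw:|w|=n+1\},\qquad[r]g=\{u\circ g:u\in[r]\}.$$
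Attach a subgroup of $G$ to each edge:
\begin{itemize}
\item $\Alt([r]\cup[s])$ to an edge $rs$ of colour less than $m$;
\item $\Alt([r_j]g_j\cup[o])$ to the edge of colour $m$ in cycle $j\geq1$;
\item $\Alt([r_0]^+\cup[o])$ to the edge of colour $m$ in cycle $0$.
\end{itemize}
Let $G_i$ be generated by the groups of the edges of colour $i$. We verify the hypotheses of Lemma~\ref{closure}.

\emph{Proper subfamilies.} The edges with colours in a proper subset of $\{1,\dots,m\}$ form a graph without cycles. Distinct components give groups with disjoint supports, so it is enough to show that each component with an edge gives a large alternating group.

That group is $\Alt(\Omega)$, where each vertex $r$ of the component contributes $[r]$ to $\Omega$, with one exception. If $r$ is joined to $o$ through the edge of colour $m$ in cycle $j$, it contributes $[r]g_j$ when $j\ge1$, and $[r]^+$ when $j=0$. This follows from three facts:
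\begin{itemize}
\item alternating groups on overlapping sets of size at least $4$ generate the alternating group of the union;
\item $\Alt([r]\cup[s])=\Alt([r]g\cup[s]g)$;
\item $\Alt([r]^+)$ and $\Alt([r]\cup[s])$ generate $\Alt([r]^+\cup[s]^+)$.
\end{itemize}
For the last one, fix $u_0\in[r]$. Conjugation yields all $3$-cycles $(u_00,\,u_01,\,u\epsilon)$ with $u\in[r]\cup[s]$, $u\neq u_0$ and $\epsilon\in\{0,1\}$, and these generate.

\emph{Generation.} Let $G'$ be generated by all the $G_i$, and let $\Omega=\bigcup_r[r]$. The edges of colour less than $m$ form a spanning tree, so $\Alt(\Omega)\le G'$.

Take $u\in[r_j]$ with $j\geq1$, and a $3$-cycle $\tau=(u,u',u'')$ with $u',u''\in[o]$. The last edge of cycle $j$ provides $\iota_u(g_j)\tau\iota_u(g_j)^{-1}$. Multiplying by $\tau^{-1}$ gives $\iota_u(g_j)\iota_{u'}(g_j)^{-1}\in G'$. By $2$-transitivity this holds for all distinct $u,u'\in\Omega$.

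So for distinct $u,u',u''\in\Omega$ and any $g,h\in G$, the group $G'$ meets both $\iota_u(g)\iota_{u'}(G)$ and $\iota_u(h)\iota_{u''}(G)$. The commutator of two such elements is $\iota_u([g,h])$. As $G$ is perfect, $\iota_u(G)\le G'$ for all $u\in\Omega$.

For $v\in[r_0]$, the last edge of cycle $0$ provides an element sending $v0,v1$ to two words $u,u'\in[o]$. It conjugates the transposition of cones $(v0w,v1w')\in\iota_v(V)$ to $(uw,u'w')$. Together with $\Alt(\Omega)$ and the $\iota_u(V)$, this gives every transposition of two disjoint cones that each lie in a cone of $\Omega$. Any transposition of disjoint cones is a product of these, and such transpositions generate $V$.

Hence $G'$ contains $V$. It also contains $\iota_0(G)$, which is $V$-conjugate to $\iota_u(G)$. So $G'=G$.
\end{proof}

\section{Getting rid of torsion}\label{notorsion}

Torsion-free monsters will play the role of finite $p$-groups. We place commuting copies of them at the vertices of triangulated spheres of all dimensions, and arrange, with finitely many relations, that distant copies generate the whole group. We use three known results.

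\begin{thm}\label{tools}
(a) \textup{(Torsion-free Higman embedding, see \cite{Chi})} A torsion-free group with a recursively enumerable presentation on countably many generators embeds in a torsion-free finitely presented group.

(b) \textup{(The inductive step of \cite[Section~3]{FFS}, for hyperbolic groups)} Let $K$ be a non-elementary subgroup of a torsion-free hyperbolic group $G$. Then $G$ has a torsion-free hyperbolic quotient $\bar G$ onto which $K$ surjects, such that $H_j(G;\Z)\to H_j(\bar G;\Z)$ is an isomorphism for $j\ge3$.

(c) \textup{(\cite[Theorem~7.1]{Hull} and its proof, with \cite[Theorems~1.1 and~1.4]{Osin})} Let $G$ be torsion-free and finitely presented. Let $K\le G$ be non-cyclic and contain a loxodromic WPD element for an action of $G$ on a hyperbolic graph. Then $G$ has a torsion-free, finitely presented, acylindrically hyperbolic quotient onto which $K$ surjects.
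\end{thm}

The next lemma is an effective version of constructions in~\cite{FFS,Pet}.

\begin{lemma}\label{monster}
There are a torsion-free finitely presented group $P$, an element $a\neq1$ of $P$, and subgroups $M_n\le P$ containing $a$, for $n\ge3$, with the following property. If $X$ is an $M_n$-CW-complex of dimension at most $n-2$ and $\dim H_*(X;k)<\infty$, then $H_*(X,X^{M_n};k)=0$.
\end{lemma}
\begin{proof}
Consider finite presentations of torsion-free hyperbolic groups with $H_n=\Z$ and $H_j=0$ for $j>n$. Closed orientable hyperbolic $n$-manifolds give examples. An algorithm can list these presentations. Indeed, hyperbolicity can be certified together with a constant~\cite{Pap}. Then the word problem and torsion-freeness are decidable, and the Rips complex computes homology and the maps induced on it.

Start with one such presentation and run through all pairs of words, beginning with a non-commuting pair $(a_n,b_n)$. If the current pair does not commute, search for finitely many relators that give a group in our list, generated by the pair, with the induced map on $H_n$ an isomorphism. The search succeeds by Theorem~\ref{tools}(b).

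The limit $M_n$ is torsion-free and recursively presented, uniformly in $n$. It has $H_n=\Z$ and no higher homology. Any two of its elements generate either $M_n$ or a cyclic group, so proper subgroups are locally cyclic. Since $M_n$ is not cyclic, $a_n\neq1$. Amalgamate all the $M_n$ by identifying the $a_n$ with one element $a$, and apply Theorem~\ref{tools}(a) to get $P$.

Write $M=M_n$. It is finitely generated and not virtually cyclic, so it has no proper subgroup of finite index. Thus it is perfect, and by Malcev's theorem it acts trivially on $H_*(X;k)$. By the exact sequence of the pair, it acts on $H_*(X,X^M;k)$ through an abelian group, hence trivially.

The stabilizers of cells outside $X^M$ have homological dimension at most $1$. So the equivariant homology of $(X,X^M)$ vanishes above degree $n-1$. It is also the abutment of a spectral sequence with $E^2_{s,t}=H_s(M;k)\otimes H_t(X,X^M;k)$. If $t$ were the top non-zero row, the corner $E^2_{n,t}\neq0$ would survive.
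\end{proof}

For $n\ge3$ let $T_n$ be an iterated barycentric subdivision of the boundary of an $(n+1)$-simplex. Call two vertices of $T_n$ \emph{far} if their combinatorial distance is at least $3$. Let $R_n\supset T_n$ be the complex whose simplices are the sets of vertices containing no far pair. We choose $T_n$, computably, so fine that the convex hull of each such set misses the barycentre. Then $R_n$ maps linearly to the punctured simplex, so $H_n(T_n;k)\to H_n(R_n;k)$ is injective.

\begin{lemma}\label{sigma}
There are a torsion-free finitely presented group $\Sigma$, a simplicial graph $\Theta$ on which it acts, and distinct vertices $v_0,v_1$ such that:

(a) there is one orbit of vertices and one of edges, and vertex stabilizers are finitely generated;

(b) $v_0$ and $v_1$ are not adjacent, have no common neighbour, and are both fixed only by the identity;

(c) for each $n$ there is a map $x\mapsto v_x$ from the vertices of $T_n$ to those of $\Theta$ that sends edges to edges, and far pairs to translates of $\{v_0,v_1\}$.
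\end{lemma}
\begin{proof}
Enumerate the vertices of all the $T_n$. Let $\pi=(x,y)$, with $x<y$, range over the adjacent pairs and the far pairs. Put $\epsilon_\pi=e$ in the first case and $\epsilon_\pi=f$ in the second. Let $\Sigma_0$ be the free group on $e,f$, the $g_x$ and the $a_\pi$. Define $b_\pi$ by
$$g_x^{-1}g_y=a_\pi\epsilon_\pi b_\pi,$$
and let $A$ be generated by all the $a_\pi$ and $b_\pi$.

The Stallings graph of $A$ has a base vertex $o$ with loops $a_\pi$, and further edges
$$o_e\xrightarrow{e}o,\qquad o_f\xrightarrow{f}o,\qquad w_y\xrightarrow{g_y}o,\qquad w_y\xrightarrow{g_x}u_\pi\xrightarrow{a_\pi}o_{\epsilon_\pi}.$$
It is folded, and it shows that the $a_\pi,b_\pi$ are a basis of $A$. A non-empty reduced word readable from both $o$ and $o_f$ is an initial segment of some $a_\pi^{-1}g_x^{-1}g_z$, and such a word never returns to $o_f$. Hence $A\cap fAf^{-1}=1$.

Next we claim that
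\begin{equation}\label{cosets}
e\notin A,\qquad f\notin A\ \cup\ Ae^{\pm1}A\ \cup\ Ae^{\pm1}Ae^{\pm1}A,
\end{equation}
with independent signs. Consider the finite oriented graphs with edges coloured $e$ or $f$ and no triangle coloured $e,e,f$. They form a free amalgamation class. Its homogeneous Fra\"\i ss\'e limit contains the graph whose edges are the pairs $\pi$, coloured by $\epsilon_\pi$.

Fix a vertex $*$ of the limit. Let $e$ and $f$ act by automorphisms such that $(*,e*)$ and $(*,f*)$ are edges of those colours. Let $g_x$ send $*$ to $x$, and let $a_\pi$ fix $*$ and send $\epsilon_\pi*$ to $g_x^{-1}y$. Then $A$ fixes $*$, and \eqref{cosets} follows.

Embed $A$ in a free group $B$ of rank two, computably on the basis. By the normal form theorem in $\Sigma_0*_AB$, the conditions \eqref{cosets} and $A\cap fAf^{-1}=1$ remain true with $B$ in place of $A$. Embed this amalgam in a group $\Sigma$ by Theorem~\ref{tools}(a). Let $\Theta$ have vertex set $\Sigma/B$ and edges $\{gB,geB\}$, and put $v_0=B$, $v_1=fB$ and $v_x=g_xB$.
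\end{proof}

Let $W$ be the graph product over $\Theta$ of copies $P_v$ of $P$, and let $a_v\in P_v$ be the copy of $a$. The group $W\rtimes\Sigma$ is torsion-free, and it is finitely presented by Lemma~\ref{orbit}. The following argument is in the spirit of Genevois~\cite{Gen}.

\begin{lemma}\label{wpd}
The element $g=a_{v_0}a_{v_1}$ is loxodromic and WPD for an action of $W\rtimes\Sigma$ on a hyperbolic graph.
\end{lemma}
\begin{proof}
The group $W\rtimes\Sigma$ acts on the CAT(0) cube complex whose vertices are the cosets in $W$ of the subgroups spanned by finite cliques~\cite{Dav}. Its hyperplanes are the $W$-translates of the hyperplanes $J_v$ dual to the edges $\{1,P_v\}$, and we label them by $v$. Crossing hyperplanes have adjacent labels, and the stabilizer of $J_v$ is $W_{\mathrm{link}(v)}\rtimes\Sigma_v$. The contact graph joins two hyperplanes when no third one separates them, and it is a quasi-tree~\cite{Hag}.

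Put $I_{2i}=g^iJ_{v_1}$ and $I_{2i+1}=g^iJ_{v_0}$. These hyperplanes are crossed in order by the $g$-invariant geodesic through $1,P_{v_0},a_{v_0},a_{v_0}P_{v_1},g$. By Lemma~\ref{sigma}(b), they are pairwise disjoint, no hyperplane crosses two of them, and only the identity stabilizes both $I_0$ and $I_1$.

A path in the contact graph between the two sides of a hyperplane must contain that hyperplane or one crossing it. So $I_i$ and $I_j$ are at distance at least $|i-j|$, and $g$ is loxodromic.

Given $d$, let $j>d+2$ be even, and suppose that $h$ moves $I_{-j}$ and $I_j$ by at most $d$. The hyperplanes $hI_0$ and $hI_1$ separate $hI_{-j}$ from $hI_j$, and are at distance more than $d+1$ from both. So they also separate $I_{-j}$ from $I_j$. Only finitely many hyperplanes do this, and $h$ is determined by $(hI_0,hI_1)$. This is the WPD condition.
\end{proof}

\begin{defi}
Let $\Xi$ be the quotient of $W\rtimes\Sigma$ that Theorem~\ref{tools}(c) provides for the free subgroup $K=\langle a_{v_0},a_{v_1}\rangle$.
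\end{defi}

\section{Proofs of the main results}\label{proofs}

\begin{proof}[Proof of Theorem~\ref{main}]
The group $\Gamma$ contains $L$, and hence $\SL_\infty(\Z)$. Proposition~\ref{fp} gives its finite presentation, built from those of $F$ and $V$ by Lemma~\ref{orbit} and the relations \eqref{rels}. It is simple by Proposition~\ref{simple} and has property~(T) by Proposition~\ref{T}.

Write $Y=C\times C^{S\smallsetminus\{0\}}$. By Proposition~\ref{simple}, Theorem~\ref{tl} applies, so $\Gamma\in\cS(p,c)$ for all $p$ and $c$. This is~$(*)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
A fixed point exists because $H^0(X^\Gamma)\cong H^0(X)\ne0$. On a closed manifold, the top mod-$2$ class of a component vanishes on every proper closed subset of that component, so $(*)$ forces $X^\Gamma=X$. On a connected locally finite complex, $\Gamma$ preserves a simplex and permutes the finitely many vertices within any given distance of it. Being infinite and simple, it fixes them all.
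\end{proof}

\begin{proof}[Proof of Theorem~\ref{V}]
The groups $nV$, including $V=1V$, are finitely generated and simple~\cite{Brin}. They act on $C\times C^{n-1}$ and contain $\iota_0(nV)$. By simplicity, $nV$ is generated by involutions that exchange two disjoint clopen sets and fix everything else. Each of these is a product of such involutions whose supports project to proper subsets of the first factor. The latter are $V$-conjugate into $\iota_0(nV)$, so Theorem~\ref{tl} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tf}]
The group $\Xi$ is infinite, torsion-free and finitely presented. Let $X$ be as in the statement, put $X_0=X^\Xi$, and take $n\geq\max(3,\dim X+2)$. All chains have coefficients in $k$.

For a vertex $x$ of $T_n$, let $M_x$ be the image in $\Xi$ of $M_n\le P_{v_x}$. For a set $\tau$ of vertices, let $X_\tau$ be the common fixed set of the $M_x$ with $x\in\tau$.

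Adjacent vertices give commuting subgroups. So repeated use of Lemma~\ref{monster} shows that $X_\tau\to X$ is a homology isomorphism for every simplex $\tau$ of $T_n$. If $x$ and $y$ are far, then $\langle M_x,M_y\rangle$ contains a conjugate of the image of $K$, so it equals $\Xi$. Hence, for a cell not in $X_0$, the vertices $x$ such that $M_x$ fixes the cell form a simplex of $R_n$, or the empty set.

For $Z=T_n$ or $Z=R_n$, consider the subcomplex
$$\mathcal B(Z)=\bigoplus_{\tau\in Z}\tau\otimes C_*(X_\tau,X_0)\ \subset\ C_*(Z)\otimes C_*(X,X_0).$$
Filtering by $\dim\tau$ shows that for $Z=T_n$ this inclusion is a homology isomorphism. Now filter $\mathcal B(R_n)$ by the skeleta of $X$. Each cell contributes the chain complex of a simplex, or nothing. So $\mathcal B(R_n)$ has no homology above degree $\dim X$.

Since $\mathcal B(T_n)\subset\mathcal B(R_n)$, the map
$$H_n(T_n)\otimes H_j(X,X_0)\longrightarrow H_n(R_n)\otimes H_j(X,X_0)$$
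is zero for every $j$. It is also injective, and $H_n(T_n)=k$. Therefore $H_*(X,X_0)=0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABJ} G. Arzhantseva, M. R. Bridson, T. Januszkiewicz, I. J. Leary, A. Minasyan, J. \'Swi\c atkowski, \emph{Infinite groups with fixed point properties}, Geom. Topol. 13 (2009).
\bibitem{BZ} J. Belk, M. C. B. Zaremsky, \emph{Twisted Brin--Thompson groups}, Geom. Topol. 26 (2022).
\bibitem{Bre} G. E. Bredon, \emph{Introduction to compact transformation groups}, Academic Press, 1972.
\bibitem{Brin} M. G. Brin, \emph{On the baker's map and the simplicity of the higher dimensional Thompson groups $nV$}, Publ. Mat. 54 (2010).
\bibitem{CFP} J. W. Cannon, W. J. Floyd, W. R. Parry, \emph{Introductory notes on Richard Thompson's groups}, Enseign. Math. 42 (1996).
\bibitem{CaK} P.-E. Caprace, M. Kassabov, \emph{Tame automorphism groups with property (T) and alternating quotients}, Trans. Amer. Math. Soc. 376 (2023).
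\bibitem{CK1} I. Chatterji, M. Kassabov, \emph{New examples of finitely presented groups with strong fixed point properties}, arXiv:0809.3719.
\bibitem{CK2} I. Chatterji, M. Kassabov, \emph{Examples of finitely presented groups with strong fixed point properties and property (T)}, arXiv:2601.22907.
\bibitem{Chi} M. Chiodo, \emph{On torsion in finitely presented groups}, Groups Complex. Cryptol. 6 (2014).
\bibitem{Dav} M. W. Davis, \emph{Buildings are CAT(0)}, in Geometry and cohomology in group theory, Cambridge Univ. Press, 1998.
\bibitem{FFS} F. Fournier-Facio, B. Sun, \emph{Dimensions of finitely generated simple groups and their subgroups}, arXiv:2503.01987.
\bibitem{Gen} A. Genevois, \emph{Acylindrical action on the hyperplanes of a CAT(0) cube complex}, preprint, 2016.
\bibitem{Hag} M. F. Hagen, \emph{Weak hyperbolicity of cube complexes and quasi-arboreal groups}, J. Topol. 7 (2014).
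\bibitem{Hel} A. Heller, \emph{A note on spaces with operators}, Illinois J. Math. 3 (1959).
\bibitem{Hull} M. Hull, \emph{Small cancellation in acylindrically hyperbolic groups}, Groups Geom. Dyn. 10 (2016).
\bibitem{Kato} M. Kato, \emph{On groups whose actions on finite-dimensional CAT(0) spaces have global fixed points}, arXiv:1804.10506.
\bibitem{Mil} J. Milnor, \emph{Introduction to algebraic $K$-theory}, Princeton Univ. Press, 1971.
\bibitem{MO} A. Minasyan, D. Osin, \emph{Acylindrically hyperbolic groups with exotic properties}, arXiv:1804.08767.
\bibitem{OAI} OpenAI, \emph{Finite algebraic envelopes and the Boone--Higman conjecture}, preprint, 2026.
\bibitem{Osin} D. Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).
\bibitem{Pap} P. Papasoglu, \emph{An algorithm detecting hyperbolic groups}, DIMACS Ser. Discrete Math. Theoret. Comput. Sci. 25 (1996).
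\bibitem{Pet} N. Petrosyan, \emph{Simple groups with strong fixed-point properties}, arXiv:2505.15761.
\bibitem{Qui} D. Quillen, \emph{The spectrum of an equivariant cohomology ring I}, Ann. of Math. 94 (1971).
\bibitem{SS} R. Sauer, E. Schesler, \emph{Higher Brin--Thompson groups are Kazhdan}, with an appendix by F. Fournier-Facio, arXiv:2610.09524.
\bibitem{Sco} E. A. Scott, \emph{The embedding of certain linear and abelian groups in finitely presented simple groups}, J. Algebra 90 (1984).
\bibitem{Zar} M. C. B. Zaremsky, \emph{Finite presentability of twisted Brin--Thompson groups}, Proc. Roy. Soc. Edinburgh Sect. A.
\end{thebibliography}

\end{document}
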